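# Regluing of Riemann Surfaces and Sofic Approximations of Thompson's Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Thompson's groups $F$, $T$, $V$, Röver's group and the braided Thompson group are shown to be sofic, by letting them change the gluing law of polygonal surfaces near a marked point.

**0. Introduction.** A group is sofic if its multiplication table can be approximated by permutations of finite sets. The notion is due to M. Gromov [1] and B. Weiss [2], and several conjectures on cellular automata and group rings are theorems for this class [1]–[4]. The standard examples come from amenable and residually finite groups by operations that preserve soficity. This includes Y. Cornulier's finitely presented sofic group which is not a limit of amenable groups [5].

Thompson's groups $F\subset T\subset V$ (see [6]) have long been test cases. The question whether $F$ is sofic is recorded in V. Pestov's survey [7]. The groups $T$ and $V$ are finitely presented, simple and non-amenable, so they are not limits of finite or amenable groups. In the literature known to me the question is open for all three groups, and no finitely presented infinite simple group is known to be sofic. I have not been able to check this against the 2026 preprints on soficity.

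These groups are often regarded as discrete versions of the diffeomorphism group of the circle. This view goes back to É. Ghys and V. Sergiescu [8] and to Yu. A. Neretin [9]. The group $T$ acts by flips on triangulations of the disc [10], [11]. L. Funar and C. Kapoudjian extended $V$ to a universal mapping class group $\mathcal B$ of genus zero [12].

The idea used here is taken from P. G. Grinevich and A. Yu. Orlov ([13], section 1.4 and Theorem 3.2; see also [14], [15]). They cut a Riemann surface along a small contour around a marked point and let the vector fields on the circle change the gluing law. The resulting flows on the space of marked surfaces have the commutators of the vector fields themselves, whatever the surface is outside the contour.

We apply this to surfaces glued from a bounded number of polygons. There are finitely many such surfaces, and a typical one looks like a tree of polygons near the marked point, as in the random models of B. Bollobás [16] and of R. Brooks and E. Makover [17]. An element of $V$ changes the gluing along the boundary of such a tree, and so permutes almost all of the finite set. We also leave a small proportion of the sides unglued. This makes the action almost free, and it allows some group elements which change the gluing at infinitely many places.

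The main result is Theorem 3.1: the group of all tree almost automorphisms of subexponential activity is sofic. For the binary tree it contains $F$, $T$, $V$ and Röver's group. In Theorem 3.2 we add level structures to the surfaces and prove that $\mathcal B$ and the braided Thompson group are sofic. The proof of Theorem 3.1 uses no results from the literature.

## Chapter 1. Groups and polygonal surfaces.

1.1. *Sofic groups.* A group $G$ is *sofic* if for every finite $\Phi\subset G$ and every $\delta>0$ there are a nonempty finite set $\Omega$ and permutations $\pi_g$ of $\Omega$, $g\in\Phi$, such that

$$\#\{\omega:\ \pi_g\pi_h\omega\ne\pi_{gh}\omega\}\le\delta|\Omega|\qquad\text{if } g,h,gh\in\Phi, \tag{1.1}$$

$$\#\{\omega:\ \pi_g\omega=\omega\}\le\delta|\Omega|\qquad\text{if } g\in\Phi,\ g\neq1. \tag{1.2}$$

Subgroups of sofic groups are sofic.

1.2. *The tree.* Fix $d\ge2$. Let $\mathcal T$ be the planar tree in which every vertex has valence $d+1$. Mark a vertex $o$ and an edge at $o$, and let $|v|$ be the distance from $o$ to $v$. Every vertex $v\ne o$ has a parent and $d$ children. The children are ordered by the cyclic order at $v$, starting from the edge to the parent.

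Let $\mathcal C$ be the Cantor set of rays starting at $o$. For $v\ne o$ let $\mathcal T_v$ be the rooted tree formed by $v$ and its descendants, and let $\mathcal C_v$ be the set of rays through $v$.

Below, a *subtree* always means a subtree of $\mathcal T$ containing $o$, identified with its set of vertices. An *exit* of a finite subtree $A$ is a vertex outside $A$ whose parent is in $A$. The set of exits is denoted by $\partial A$, and

$$|\partial A|=(d-1)|A|+2. \tag{1.3}$$

The sets $\mathcal C_v$, $v\in\partial A$, partition $\mathcal C$. Conversely, every finite partition of $\mathcal C$ into sets $\mathcal C_w$ comes from a unique finite subtree, namely the set of proper ancestors of the vertices $w$.

A subtree $S$ is *thin* if

$$\sum_{v\in S}q^{|v|}<\infty\qquad\text{for all } 0<q<1. \tag{1.4}$$

Finite subtrees and rays are thin, and so is a finite union of thin subtrees.

1.3. *The group $G_d$.* Let $g$ be a homeomorphism of $\mathcal C$. A vertex $v\neq o$ is *regular* for $g$ if the restriction of $g$ to $\mathcal C_v$ is induced by an isomorphism of rooted trees $\mathcal T_v\to\mathcal T_w$. We then write $w=gv$. The vertex is *rigid* for $g$ if, in addition, this isomorphism preserves the order of children at every vertex.

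Both properties pass to descendants. Hence the sets

$$R_g=\{o\}\cup\{v:\ v\text{ is not regular}\},\qquad S_g=\{o\}\cup\{v:\ v\text{ is not rigid}\}$$

are subtrees, and $R_g\subset S_g$. The homeomorphisms with finite $R_g$ are the almost automorphisms of $\mathcal T$ [9]. We put

$$G_d=\{g:\ R_g\text{ is finite and }S_g\text{ is thin}\}$$

and call its elements almost automorphisms of *subexponential activity*.

Suppose that all exits of a finite subtree $A$ are regular for $g$. The sets $\mathcal C_{gv}$, $v\in\partial A$, partition $\mathcal C$. So the vertices $gv$ are the exits of a finite subtree, which we denote by $g[A]$. By (1.3),

$$|g[A]|=|A|. \tag{1.5}$$

*Lemma 1.1.* $G_d$ is a group.

*Proof.* Let $g,h\in G_d$. The map $v\mapsto hv$ is a bijection from the complement of $R_h$ onto the complement of $h[R_h]$, and it changes $|v|$ by a bounded amount. For $v\notin R_h$ the vertex $hv$ is regular for $h^{-1}$, and it is rigid for $h^{-1}$ if $v$ is rigid for $h$. Hence $h^{-1}\in G_d$.

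For all but finitely many $v$ we have $v\notin R_h$ and $hv\notin R_g$. Such a vertex is regular for $gh$, and it is rigid for $gh$ unless $v\in S_h$ or $hv\in S_g$. Hence $gh\in G_d$. ∎

1.4. *Examples.* Fix a child $u$ of $o$ and identify $\mathcal C_u$ with the set of infinite words in $d$ letters. Extend homeomorphisms of $\mathcal C_u$ by the identity to $\mathcal C$.

1) The Higman–Thompson group $V_d$ consists of the homeomorphisms given by finitely many prefix replacements $a_i\xi\mapsto b_i\xi$. For these $S_g$ is finite, so $V_d\subset G_d$. In particular $F\subset T\subset V=V_2\subset G_2$.

2) An automorphism of the rooted $d$-ary tree has polynomial activity [18] if the number of its nontrivial sections at level $k$ is bounded by a polynomial in $k$. Such automorphisms lie in $G_d$. So if $H$ is a self-similar group of polynomial activity, then $G_d$ contains the Nekrashevych group $\langle V_d,H\rangle$ [19].

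3) The generators of the first Grigorchuk group have at most two nontrivial sections at each level. Together with $V$ they generate Röver's finitely presented simple group [20], which therefore lies in $G_2$.

1.5. *Polygonal surfaces.* Take finitely many oriented regular $(d+1)$-gons and an involution of the set of their sides. Glue, compatibly with the orientations, the sides which the involution interchanges. The sides which it fixes are called *free* and form the boundary.

By a *surface* we mean a connected object of this kind with one marked side. Surfaces are considered up to isomorphisms which preserve the polygons, the cyclic orders of their sides, the gluing and the marked side. The polygons are not numbered. By connectedness, an isomorphism between two surfaces is unique if it exists.

Regard each vertex of $\mathcal T$ as a polygon and the edges at this vertex as its sides. A surface $X$ can be developed onto $\mathcal T$ as follows. Send $o$ to the marked polygon, matching the marked sides and the cyclic orders. Then continue across every side whose image is not free. This gives a subtree $\mathcal T(X)$ and a map $p$ from its vertices to the polygons of $X$.

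A *stop* of $X$ is a vertex outside $\mathcal T(X)$ whose parent is in $\mathcal T(X)$. Stops correspond to free sides, and a ray contains at most one stop. A finite subtree $A$ is *embedded* in $X$ if $A\subset\mathcal T(X)$ and $p$ is injective on $A$.

## Chapter 2. Change of the gluing law.

Here we construct a partial action of $G_d$ on surfaces and a probability measure which it preserves.

2.1. *The construction.* Let $g\in G_d$. A finite subtree $A$ is *adapted* to $(g,X)$ if

1) $A$ is embedded in $X$;

2) every exit of $A$ is regular for $g$;

3) every exit of $A$ is rigid for $g$ or is a stop of $X$.

For such $A$, the sides of the polygons $p(A)$ are of two kinds. The inner sides correspond to the edges of $A$. The outer sides are in bijection with $\partial A$, and they form the contour along which we cut.

Remove the polygons $p(A)$ and insert the polygons of $g[A]$, glued to one another as in $\mathcal T$. For each $v\in\partial A$, let the new outer side $gv$ take the place of the old outer side $v$. It is free if the old side was free. Otherwise it is glued to the partner of the old side, or to the replacement of that partner if the partner was also an outer side. The new marked side is the marked side of $o\in g[A]$.

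Denote the result by $gX$. It is connected, since one connected piece has been replaced by another. By (1.5) it has as many polygons as $X$, and it has as many free sides. The subtree $g[A]$ is embedded in $gX$, and for $v\in\partial A$

$$gv\text{ is a stop of }gX\iff v\text{ is a stop of }X. \tag{2.1}$$

*Lemma 2.1.* The surface $gX$ does not depend on the choice of the adapted subtree.

*Proof.* Let $A$ and $A'$ be adapted. Every exit of $A\cap A'$ is an exit of $A$ or of $A'$, so $A\cap A'$ is adapted. We may therefore assume $A\subset A'$.

If $A\ne A'$, take $v\in\partial A\cap A'$. It is not a stop, because $A'\subset\mathcal T(X)$. So it is rigid, and so are its children. Thus $A\cup\{v\}$ is adapted, and $g[A\cup\{v\}]=g[A]\cup\{gv\}$.

Regluing along $A$ keeps the polygon $p(v)$ and attaches it to $g[A]$ at the exit $gv$. Regluing along $A\cup\{v\}$ puts a new polygon in that place. Since $g$ preserves the order of the children of $v$, the other $d$ sides of the new polygon are glued exactly as those of $p(v)$ were. The two results are isomorphic, and induction on $|A'\setminus A|$ finishes the proof. ∎

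We say that $gX$ *is defined* if an adapted subtree exists.

*Remark.* Let $d=2$, let $A$ consist of two adjacent vertices, and let $g$ move its four exits rigidly one step in the cyclic order. Then $X\mapsto gX$ flips the diagonal of a quadrilateral, as in [10], [11].

2.2. *The composition law.* The next lemma plays the part of the commutation relations in [13].

*Lemma 2.2.* If one subtree $A$ is adapted to both $(h,X)$ and $(gh,X)$, then $g(hX)$ is defined and

$$g(hX)=(gh)X. \tag{2.2}$$

The map $X\mapsto hX$ is injective on the set where it is defined.

*Proof.* The subtree $B=h[A]$ is embedded in $hX$, and its exits are the vertices $hv$, $v\in\partial A$. Since $v$ is regular for $h$ and $gh$, the vertex $hv$ is regular for $g$, and $g(hv)=(gh)v$. If $v$ is a stop of $X$, then $hv$ is a stop of $hX$ by (2.1). Otherwise $v$ is rigid for $h$ and $gh$, so $hv$ is rigid for $g$. Hence $B$ is adapted to $(g,hX)$.

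Both sides of (2.2) are now obtained from $X$ by replacing $p(A)$ with $g[B]=(gh)[A]$, where the outer side $(gh)v$ takes the place of $v$. This proves (2.2).

Every embedded subtree is adapted to $(1,X)$, and $1X=X$. Taking $g=h^{-1}$ gives $h^{-1}(hX)=X$, which proves injectivity. ∎

2.3. *The invariant measure.* Take $n$ numbered polygons with numbered sides, and mark the first side of the first polygon. Let $\mathcal I_{n,m}$ be the set of involutions of the $(d+1)n$ sides with exactly $m$ fixed points. We assume that $(d+1)n-m$ is even and nonnegative.

For $\iota\in\mathcal I_{n,m}$ let $X(\iota)$ be the connected component of the marked polygon, with the numbering forgotten. Put

$$N(X)=\#\{\iota\in\mathcal I_{n,m}:\ X(\iota)=X\}.$$

*Lemma 2.3.* $N(gX)=N(X)$ whenever $gX$ is defined.

*Proof.* Let $X$ have $k\le n$ polygons and $j$ free sides. Isomorphisms of surfaces are unique. So an involution $\iota$ with $X(\iota)=X$ is the same as a pair of the following data.

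The first is a placement of the polygons of $X$ among the numbered ones, respecting the marked side and the cyclic orders. There are $(d+1)^{k-1}(n-1)!/(n-k)!$ placements. The second is an involution of the remaining $(d+1)(n-k)$ sides with $m-j$ fixed points.

Thus $N(X)$ depends only on $k$ and $j$, and it is zero for $k>n$. Regluing preserves $k$ and $j$. ∎

Consider the finite set

$$\Omega_{n,m}=\{(X,i):\ 1\le i\le N(X)\}.$$

Under the uniform measure on $\Omega_{n,m}$, the surface $X$ has the distribution of $X(\iota)$ for uniform $\iota$. By Lemmas 2.2 and 2.3 the formula

$$\pi_g(X,i)=(gX,i) \tag{2.3}$$

defines an injection of a subset of $\Omega_{n,m}$ into $\Omega_{n,m}$. We extend it in any way to a permutation $\pi_g$.

2.4. *A typical surface near the marked point.* Fix $0<\varepsilon<1$. Let $n\to\infty$, and choose $m=m(n)$ of the required parity so that $m/((d+1)n)\to\varepsilon$.

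*Lemma 2.4.* Let $A$ be a finite subtree and $J\subset\partial A$. The proportion of points $(X,i)\in\Omega_{n,m}$ for which $A$ is embedded in $X$ and every vertex of $J$ is a stop tends to

$$(1-\varepsilon)^{|A|-1}\varepsilon^{|J|}. \tag{2.4}$$

*Proof.* Reveal the values of $\iota$ one at a time. First take the $|A|-1$ sides leading from a vertex of $A$ to a child in $A$, in order of distance from $o$. Then take the sides leading to $J$. Stop as soon as the required event fails.

At each step only a bounded number of values is known. Given these values, $\iota$ is a uniform involution of the unrevealed sides with the remaining number of fixed points. So the next side is free with probability $\varepsilon+o(1)$. It is glued to a polygon already met with probability $O(1/n)$, and to a new polygon with probability $1-\varepsilon+o(1)$.

The event requires a new polygon at each of the first $|A|-1$ steps and a free side at each of the last $|J|$ steps. Multiplying the probabilities gives (2.4). ∎

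## Chapter 3. Sofic approximations.

3.1. *Almost automorphisms of subexponential activity.*

*Theorem 3.1.* For every $d\ge2$ the group $G_d$ is sofic. In particular, the following groups are sofic: Thompson's groups $F$, $T$, $V$, the Higman–Thompson groups $V_d$, Röver's group, and the Nekrashevych groups of self-similar groups of polynomial activity.

*Proof.* Fix a finite set $\Phi\subset G_d$ and $0<\delta<1$.

1) *Choice of subtrees.* For each $g\in\Phi\setminus\{1\}$ choose a ray $\xi_g$ with $g\xi_g\ne\xi_g$. On it choose a vertex $v_g$, regular for $g$ and so far from $o$ that

$$\mathcal C_{v_g}\cap\mathcal C_{gv_g}=\emptyset. \tag{3.1}$$

Let $R$ be a finite subtree containing all $R_g$, $g\in\Phi$, and all the vertices $v_g$, $gv_g$. Let $S$ be the union of $R$, all $S_g$, $g\in\Phi$, and all the rays $\xi_g$, $g\xi_g$. Then $S$ is thin. Choose $\varepsilon>0$ with

$$(|R|+|\Phi|)\,\varepsilon<\delta.$$

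A finite subtree has exactly one exit on each ray. Call a finite subtree $A$ *good* if $R\subset A\subset S$ and, for each $g\in\Phi\setminus\{1\}$, the element $g$ does not send the exit of $A$ on $\xi_g$ to the exit of $A$ on $g\xi_g$.

2) *Most of the weight is on good subtrees.* Delete the edges of $S$ independently with probability $\varepsilon$, and let $\mathbf A$ be the component of $o$. Its expected size is $\sum_{v\in S}(1-\varepsilon)^{|v|}$, which is finite by (1.4). So $\mathbf A$ is almost surely finite. For a finite subtree $A\subset S$,

$$\mathbb P(\mathbf A=A)=(1-\varepsilon)^{|A|-1}\varepsilon^{|\partial A\cap S|}. \tag{3.2}$$

The probability that $\mathbf A$ does not contain $R$ is at most $|R|\varepsilon$.

Let $g\in\Phi\setminus\{1\}$. It maps the part of $\xi_g$ after $v_g$ isometrically onto the part of $g\xi_g$ after $gv_g$. By (3.1) these two parts have no common edge. If $R\subset\mathbf A$ and the condition on exits fails for $g$, then the first deleted edge has the same position in both parts. This has probability

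$$\sum_{k\ge0}\varepsilon^2(1-\varepsilon)^{2k}=\frac{\varepsilon}{2-\varepsilon}\le\varepsilon.$$

Hence $\mathbf A$ is good with probability greater than $1-\delta$. Choose a finite family $\mathcal A$ of good subtrees for which the numbers (3.2) have sum greater than $1-\delta$.

3) *Passage to surfaces.* For $A\in\mathcal A$ let $E_A\subset\Omega_{n,m}$ be the set of $(X,i)$ such that $A$ is embedded in $X$ and every vertex of $\partial A\cap S$ is a stop of $X$. On $E_A$ we have $A=S\cap\mathcal T(X)$, so the sets $E_A$ are disjoint.

By Lemma 2.4 the proportion of $E_A$ tends to (3.2). Fix $n$ so large that

$$E=\bigcup_{A\in\mathcal A}E_A\quad\text{satisfies}\quad |E|>(1-\delta)|\Omega_{n,m}|. \tag{3.3}$$

It remains to show that no point of $E$ is counted in (1.1) or (1.2).

4) *Multiplication.* Let $(X,i)\in E_A$ and $g\in\Phi$. The exits of $A$ are regular for $g$, because $R_g\subset A$. Those in $S$ are stops. Those outside $S$ are rigid, because $S_g\subset S$. So $A$ is adapted to $(g,X)$ for all $g\in\Phi$ at once. If $g,h,gh\in\Phi$, then Lemma 2.2 and (2.3) give

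$$\pi_g\pi_h(X,i)=(g(hX),i)=((gh)X,i)=\pi_{gh}(X,i).$$

5) *Absence of fixed points.* Let $(X,i)\in E_A$ and $g\in\Phi\setminus\{1\}$. Let $w$ and $w'$ be the exits of $A$ on $\xi_g$ and $g\xi_g$. Both lie in $S$, so both are stops of $X$. By (2.1), $gw$ is a stop of $gX$, and it lies on $g\xi_g$.

Thus the only stop of $X$ on the ray $g\xi_g$ is $w'$, and the only stop of $gX$ on this ray is $gw$. These vertices differ, since $A$ is good. Isomorphic surfaces have the same stops, so $gX\ne X$.

This proves (1.1) and (1.2). The remaining assertions follow from 1.4. ∎

3.2. *Consequences.* The groups $T$, $V$ and Röver's group are finitely presented, infinite and simple [6], [20]. This gives:

*Corollary 3.1.* There exist finitely presented infinite simple sofic groups.

Every sofic group $G$ has the following three properties. Every injective cellular automaton over $G$ with finite alphabet is surjective [1], [2]. In the group algebra of $G$ over any field, $ab=1$ implies $ba=1$ [3]. If $G$ is countable, its von Neumann algebra embeds in an ultrapower of the hyperfinite $\mathrm{II}_1$ factor [4]. Hence:

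*Corollary 3.2.* The groups $F$, $T$, $V$ satisfy Gottschalk's surjunctivity conjecture and Kaplansky's direct finiteness conjecture, and their von Neumann algebras are Connes embeddable.

A finitely presented group is *stable in permutations* if permutations which almost satisfy its relations are always close, in the normalized Hamming distance, to permutations which satisfy them exactly. A sofic group with this property is residually finite [21]. An infinite simple group is not residually finite, so:

*Corollary 3.3.* The groups $T$, $V$ and Röver's group are not stable in permutations.

3.3. *The universal mapping class group.* Now let $d=2$. Fix a pair of pants with a rotation of order three permuting its boundary circles, and parametrize these circles compatibly with the rotation.

Given a surface $X$, replace each triangle by a copy of this pair of pants. Glue the circles corresponding to glued sides by a fixed orientation-reversing involution of the circle. Attach a punctured disc to each free circle. Call the result $\Sigma(X)$. Its topological type depends only on the number $k$ of triangles and the number $j$ of free sides.

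The same construction applied to $\mathcal T$ gives a sphere minus a Cantor set, denoted by $\Sigma$. Let $\Sigma_A$ and $\Sigma_v$ be its parts corresponding to a finite subtree $A$ and to $\mathcal T_v$. The order-preserving isomorphism $\mathcal T_v\to\mathcal T_w$ induces a *standard* homeomorphism $\Sigma_v\to\Sigma_w$. A homeomorphism of $\Sigma$ is *standard outside $A$* if it is standard on $\Sigma_v$ for all $v\in\partial A$.

The group $\mathcal B$ consists of the isotopy classes of orientation-preserving homeomorphisms of $\Sigma$ which are standard outside some finite subtree. The action on ends gives a homomorphism $f\mapsto\bar f$ from $\mathcal B$ to $G_2$. We use three known facts.

a) The kernel of $f\mapsto\bar f$ is the direct limit of the mapping class groups $\mathrm{Mod}(\Sigma_A)$, with the boundary fixed pointwise. The group $\mathcal B$ contains the braided Thompson group $BV$ of M. Brin and P. Dehornoy [22], [23]. See [12].

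b) The mapping class group of a closed oriented surface with finitely many punctures is residually finite [24], [25].

c) If a compact connected subsurface and all components of its complement have negative Euler characteristic, then its mapping class group injects into that of the ambient surface ([25], Theorem 3.18).

*Theorem 3.2.* The group $\mathcal B$ is sofic. In particular, $BV$ is sofic.

*Proof.* Fix a finite set $\Phi\subset\mathcal B$ and $0<\delta<1$. Represent each $f\in\Phi$ by a homeomorphism, also written $f$, which is standard outside a finite subtree.

Suppose that $f$ is standard outside a subtree $A$ embedded in $X$. Then $A$ is adapted to $(\bar f,X)$, and we obtain a homeomorphism

$$f_X:\ \Sigma(X)\to\Sigma(\bar fX),$$

equal to $f$ on $\Sigma_A$ and to the identity on the remaining pieces. The proof of Lemma 2.1 shows that $f_X$ does not depend on $A$. Indeed, $f$ is standard outside the intersection of two such subtrees, and adding an exit to $A$ adds a pair of pants on which $f$ is standard.

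By a), there is a finite subtree $R_0$ with the following properties. All $f\in\Phi$ are standard outside $R_0$. Whenever $f,h,fh\in\Phi$, the map $f$ is standard outside $\bar h[R_0]$, and $f\circ h$ is isotopic to the representative of $fh$ by an isotopy which is constant outside $\Sigma_{R_0}$. So, if $R_0$ is embedded in $X$,

$$f_{\bar hX}\circ h_X\ \text{ is isotopic to }\ (fh)_X. \tag{3.4}$$

Apply the proof of Theorem 3.1 to $\{\bar f:\ f\in\Phi\}$, taking $R$ to contain $R_0\cup\partial R_0$. We obtain $E\subset\Omega_{n,m}$ satisfying (3.3), and $R$ is embedded in $X$ for all $(X,i)\in E$.

For each of the finitely many types $(k,j)$ occurring in $\Omega_{n,m}$, fix a reference surface $\Sigma_{k,j}$. For each $X$ of this type fix an orientation-preserving homeomorphism $\mu_X:\Sigma(X)\to\Sigma_{k,j}$. Whenever $f_X$ is defined, put

$$c(f,X)=[\mu_{\bar fX}\circ f_X\circ\mu_X^{-1}]\in\mathrm{Mod}(\Sigma_{k,j})\subset M:=\prod_{k,j}\mathrm{Mod}(\Sigma_{k,j}).$$

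There are finitely many such elements. By b), $M$ has a finite quotient $Q$ in which the nontrivial ones remain nontrivial. The formula

$$\tilde\pi_f(X,i,q)=(\bar fX,\ i,\ c(f,X)\,q)$$

defines a partial injection of $\Omega_{n,m}\times Q$, which we extend to a permutation. By step 4 of the preceding proof and (3.4), we have $\tilde\pi_f\tilde\pi_h=\tilde\pi_{fh}$ on $E\times Q$ whenever $f,h,fh\in\Phi$.

Let $f\in\Phi\setminus\{1\}$ and $(X,i)\in E$. If $\bar f\ne1$, then $\bar fX\ne X$ by step 5. If $\bar f=1$, then $f$ is a nontrivial element of $\mathrm{Mod}(\Sigma_{R_0})$. Since $R_0\cup\partial R_0$ is embedded in $X$, every component of the complement of $\Sigma_{R_0}$ in $\Sigma(X)$ contains one of the pairs of pants and so has negative Euler characteristic. By c), $c(f,X)\neq1$, and hence $c(f,X)q\ne q$.

In both cases $\tilde\pi_f$ has no fixed point in $E\times Q$. This proves (1.1) and (1.2). ∎

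*Remark.* Condition (1.4) is what allows a small proportion of free sides to cut $S$ down to a finite subtree. It fails for the whole tree $\mathcal T$, so the argument does not cover the full group of almost automorphisms. Nor does it cover the Brin–Thompson groups $nV$, $n\ge2$, which have property (T) for large $n$ [26]. It gives no information on the amenability of $F$.

## References

1. M. Gromov, Endomorphisms of symbolic algebraic varieties, J. Eur. Math. Soc. 1 (1999).
2. B. Weiss, Sofic groups and dynamical systems, Sankhyā Ser. A 62 (2000).
3. G. Elek, E. Szabó, Sofic groups and direct finiteness, J. Algebra 280 (2004).
4. G. Elek, E. Szabó, Hyperlinearity, essentially free actions and $L^2$-invariants. The sofic property, Math. Ann. 332 (2005).
5. Y. Cornulier, A sofic group away from amenable groups, Math. Ann. 350 (2011).
6. J. W. Cannon, W. J. Floyd, W. R. Parry, Introductory notes on Richard Thompson's groups, Enseign. Math. 42 (1996).
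7. V. Pestov, Hyperlinear and sofic groups: a brief guide, Bull. Symbolic Logic 14 (2008).
8. É. Ghys, V. Sergiescu, Sur un groupe remarquable de difféomorphismes du cercle, Comment. Math. Helv. 62 (1987).
9. Yu. A. Neretin, On combinatorial analogs of the group of diffeomorphisms of the circle, Izv. Ross. Akad. Nauk Ser. Mat. 56 (1992).
10. R. C. Penner, Universal constructions in Teichmüller theory, Adv. Math. 98 (1993).
11. P. Lochak, L. Schneps, The universal Ptolemy–Teichmüller groupoid, in: Geometric Galois Actions 2, Cambridge Univ. Press, 1997.
12. L. Funar, C. Kapoudjian, On a universal mapping class group of genus zero, Geom. Funct. Anal. 14 (2004).
13. P. G. Grinevich, A. Yu. Orlov, Flag spaces in KP theory and Virasoro action on $\det D_j$ and Segal–Wilson $\tau$-function, preprint CLNS 945/89, Cornell University, 1989.
14. M. L. Kontsevich, The Virasoro algebra and Teichmüller spaces, Funct. Anal. Appl. 21 (1987).
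15. A. A. Beilinson, V. V. Schechtman, Determinant bundles and Virasoro algebras, Comm. Math. Phys. 118 (1988).
16. B. Bollobás, A probabilistic proof of an asymptotic formula for the number of labelled regular graphs, European J. Combin. 1 (1980).
17. R. Brooks, E. Makover, Random construction of Riemann surfaces, J. Differential Geom. 68 (2004).
18. S. Sidki, Automorphisms of one-rooted trees: growth, circuit structure, and acyclicity, J. Math. Sci. 100 (2000).
19. V. Nekrashevych, Cuntz–Pimsner algebras of group actions, J. Operator Theory 52 (2004).
20. C. E. Röver, Constructing finitely presented simple groups that contain Grigorchuk groups, J. Algebra 220 (1999).
21. L. Glebsky, L. M. Rivera, Almost solutions of equations in permutations, Taiwanese J. Math. 13 (2009).
22. M. G. Brin, The algebra of strand splitting. I. A braided version of Thompson's group $V$, J. Group Theory 10 (2007).
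23. P. Dehornoy, The group of parenthesized braids, Adv. Math. 205 (2006).
24. E. K. Grossman, On the residual finiteness of certain mapping class groups, J. London Math. Soc. 9 (1974).
25. B. Farb, D. Margalit, A Primer on Mapping Class Groups, Princeton Univ. Press, 2012.
26. R. Sauer, E. Schesler, with an appendix by F. Fournier-Facio, Higher Brin–Thompson groups are Kazhdan, arXiv:2610.09524.
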